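\documentclass[11pt]{article}
\usepackage{fullpage,mathptmx,microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\deq}{\mathrel{\mathop:}=}
\newcommand{\vt}{\vartheta}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SBM}{SBM}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\cyc}{cyc}

\title{The Memory Cost of Community Detection\\ above the Kesten--Stigum Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

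\begin{document}
\maketitle

\begin{abstract}
We prove an unconditional memory lower bound for community detection in the sparse stochastic block model, in the regime where polynomial-time algorithms succeed. Consider two symmetric communities with expected degree $d>1$ and planted eigenvalue $\sqrt d\le|\mu|<d$. An algorithm that makes $p$ passes over the edges with $s$ bits of memory can neither detect nor weakly recover the communities unless $ps\ge n^{\log d/(2\log|\mu|)}$, up to logarithmic factors. This holds even when the edges arrive in random order. The exponent always exceeds $1/2$, and it tends to the optimal value $1$ at the Kesten--Stigum threshold. In contrast, $O(\log n)$ qubits and $n^{1/2+o(1)}$ passes suffice for detection down to the threshold. The resulting exponential gap between classical and quantum memory holds for every block model above the threshold with positive edge rates and a common expected degree.

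Both results use the Bethe Hessian. The quantum algorithm tests for its informative outlier. The lower bound rests on a spectral gap for the Bethe Hessian of the subgraph that a classical algorithm has exposed.
\end{abstract}

\section{Introduction}

The stochastic block model is the standard setting in which to ask what resources are needed to find communities in a network. Each vertex receives a hidden label, and each pair of vertices is joined with a probability determined by their labels \cite{HLL}. At fixed expected degree $d$, the two basic tasks are \emph{detection}, which is to distinguish the graph from an Erd\H{o}s--R\'enyi graph, and \emph{weak recovery}, which is to estimate the labels better than by chance.

When the resource is time, the dividing line is believed to be the Kesten--Stigum threshold $|\mu|=\sqrt d$, where $\mu$ is the leading nontrivial eigenvalue of the model \cite{DKMZ}. Both tasks can be solved in polynomial time above it \cite{Mas,MNS18,BLM}. For two symmetric communities, weak recovery is impossible below it \cite{MNS15}. A particularly simple method uses the Bethe Hessian
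\[
H(t,G)\deq(t^2-1)I+D-tA,
\]
where $A$ and $D$ are the adjacency and degree matrices of $G$. It was proposed in \cite{SKZ} and analyzed in \cite{SZ}. Dong and McKenzie recently showed that its negative eigenvalues and their eigenvectors reach the threshold for every $d>1$ \cite{DM1,DM2}.

Part of the appeal of the Bethe Hessian is that it is smaller than the non-backtracking matrix. Still, these methods all keep at least one number for each vertex. It is natural to ask whether that much memory is needed. We study this question in the streaming model, where an algorithm with $s$ bits of memory reads the list of edges $p$ times. Algorithms with sublinear memory are known when the degree grows \cite{YLP}.

Lower bounds have mostly been developed for related planted instances of Max-Cut. In one pass, these need memory $\Omega(\sqrt n)$ in random order \cite{KKS} and $\Omega(n)$ in adversarial order \cite{KK}. For arbitrarily many passes, Fei, Minzer and Wang proved $ps=\Omega(n^{1/3})$ \cite{FMW1} and then $ps=\Omega(\sqrt n)$ \cite{FMW2}. The latter paper goes beyond $\sqrt n$ when $p=o(\log n)$, and for constraint problems with further structure, such as pairwise independence. That noise can push a problem past the scale $\sqrt n$ is also the theme of the recent work \cite{WX}. To our knowledge, no lower bound on $ps$ beyond $\sqrt n$ was known for the block model above the Kesten--Stigum threshold.

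In this work, we prove such a bound, and we show that quantum memory escapes it. The precise statements are Theorems~\ref{thm:classical} and~\ref{thm:quantum}.

\begin{thm}[Informal]
Consider a block model with positive edge rates and common expected degree $d>1$, above the Kesten--Stigum threshold. Classical detection or weak recovery requires $ps\ge n^{\alpha-o(1)}$ for an explicit $\alpha>1/2$. For two symmetric communities, and for any number of symmetric assortative communities,
\[
\alpha=\frac{\log d}{2\log|\mu|}.
\]
A quantum algorithm detects the communities with $O(\log n)$ qubits and $n^{1/2+o(1)}$ passes.
\end{thm}

Storing the graph gives $ps=O(n\log n)$. In the symmetric models, the theorem says that this is nearly the best possible close to the threshold. The same is true at any fixed signal-to-noise ratio $\mu^2/d$ once $d$ is a large constant.

The main difficulty is that an algorithm with $ps\gg\sqrt n$ can find cycles. Following \cite{GPW,FMW1,FMW2}, we split what the algorithm has learned into a small set $F$ of exposed edges and a diffuse remainder. Below the scale $\sqrt n$, the graph $F$ is a forest, which carries no evidence of communities. Above that scale, $F$ can have polynomially many cycles. We must show that their total weight is small when a cycle of length $\ell$ is given weight $(|\mu|/d)^\ell$. This is false for general small subgraphs, since the graph does contain short cycles.

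The first idea is to control the cycles without following the steps of the algorithm. We run the same algorithm on an auxiliary block model with many communities. In that model, every exposed cycle makes the algorithm's record more likely. The diffuse remainder has almost no effect, as long as the total weight of the \emph{paths} in $F$ is much less than $n$. Since probabilities sum to one, few records can have a large cycle weight. Thus few paths imply few cycles.

The second idea is a deterministic converse. If the cycles of a graph have small weight, then its Bethe Hessian is positive definite, with a gap determined by the volume growth of the graph. This is a weighted relative of the Moore bound \cite{AHL,HKM}. The inverse of the Bethe Hessian counts non-backtracking walks, so few cycles imply few paths. Moreover, this conclusion holds at a slightly \emph{larger} signal strength. We can therefore alternate the two implications, raising the signal from nearly zero to its true value.

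The quantum algorithm uses the fact that the Bethe Hessian is sparse and Hermitian. A constant number of passes implements one step of a quantum walk, and standard tools \cite{BHMT,CKS} then test for the outlier located in \cite{DM2}. The simulation of quantum queries by passes appears in \cite{Mon}. Exponential savings in quantum memory are known for several other streaming problems, in some cases with a single pass \cite{KPV,Zhao,WY}. Here the saving occurs for the usual block model, with no side information.

\section{Main Results}

\subsection{The Stochastic Block Model}

Fix $r\ge2$, a symmetric $r\times r$ matrix $P$ with positive entries, and a distribution $\pi$ on $[r]$ with full support. To sample $G\sim\SBM_n(P,\pi)$:
\begin{enumerate}
\item Draw labels $\sigma(u)\sim\pi$ independently for $u\in[n]$.
\item Join each pair $uv$ independently with probability $P_{\sigma(u),\sigma(v)}/n$.
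\end{enumerate}
We assume throughout that
\begin{equation}\label{eq:degree}
d\deq\sum_{b=1}^rP_{ab}\pi_b>1\qquad\text{does not depend on }a.
\end{equation}
We write $\PP$ for this model and $\PP_0$ for the Erd\H{o}s--R\'enyi model with edge probability $p_0\deq d/n$. As in \cite{DM2}, weak recovery means that the overlap
\[
\ov(\sigma,\widehat\sigma)\deq\max_{\tau\in S_r}\frac1n\sum_{u=1}^n\Big[\one_{\{\sigma(u)=\tau(\widehat\sigma(u))\}}-\pi_{\tau(\widehat\sigma(u))}\Big]
\]
exceeds a positive constant with probability tending to one. The constants $C$ and $c$ may depend on $(P,\pi)$ and may change from line to line. We always take $n$ sufficiently large.

\subsection{Informative eigenvalues}

Let $d=\mu_1>|\mu_2|\ge\dots\ge|\mu_r|$ list the eigenvalues $\mu_i$ of $Q\deq P\diag(\pi)$ by absolute value. Choose eigenfunctions $\varphi_i$ orthonormal in $L^2(\pi)$ with $\varphi_1=\one$, and put $X_i(u)\deq\varphi_i(\sigma(u))$. The model is above the Kesten--Stigum threshold if $|\mu_2|>\sqrt d$.

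\begin{dfn}
The \emph{memory exponent} of the model is
\[
\alpha\deq\frac{\log d}{2\log\mu_*}\in\Big(\frac12,1\Big],\qquad\text{where}\qquad\mu_*\deq\max\Big\{\sqrt d,\ d-\min_{a,b}P_{ab}\Big\}.
\]
\end{dfn}

We always have $|\mu_2|\le d-\min P_{ab}$. Equality holds for two symmetric communities. It also holds whenever all off-diagonal entries of $P$ equal $\min P_{ab}$, which includes the symmetric assortative models.

\subsection{Streaming algorithms}

A \emph{classical $(p,s)$-algorithm} has $s$ bits of memory and reads the edges of $G$ in $p$ passes, in the same order each time. Each memory update is an arbitrary function of the current memory, the current edge, the number of the pass, and a random string that is stored for free. The output is a function of the final memory and the random string. A \emph{quantum $(p,s)$-algorithm} has $s$ qubits. It applies a quantum channel determined by the current edge and the number of the pass, and it measures its memory at the end. Both kinds may also update their memory between passes. All algorithms may depend on $(P,\pi)$.

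\subsection{Our result}

\begin{thm}[Classical lower bound]\label{thm:classical}
There is an absolute constant $C_0$ with the following property. Let $(P,\pi)$ satisfy \eqref{eq:degree}, and let $Y$ be the output of a classical $(p,s)$-algorithm that reads the edges in uniformly random order, where
\[
ps\le n^\alpha/\log^{C_0}n.
\]
Then, uniformly over such algorithms,
\begin{equation}\label{eq:tv}
d_{\mathrm{TV}}\Big(\mathrm{Law}_{\PP}\big(Y,\sigma(1),\sigma(2)\big),\ \mathrm{Law}_{\PP_0}(Y)\otimes\pi\otimes\pi\Big)\longrightarrow0.
\end{equation}
In particular, the algorithm distinguishes $\PP$ from $\PP_0$ with advantage $o(1)$. If it also writes a labeling $\widehat\sigma$ on a write-only tape that does not count toward its memory, then $\ov(\sigma,\widehat\sigma)\to0$ in probability.
\end{thm}

A small memory cannot hold a whole labeling. We therefore measure recovery for the quantum algorithm by its ability to compare two given vertices. Define the centered variable
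\[
\Psi\deq\frac{\one_{\{\sigma(1)=\sigma(2)\}}}{\pi_{\sigma(1)}}-1=\sum_{i\ge2}X_i(1)X_i(2).
\]

\begin{thm}[Quantum detection and recovery]\label{thm:quantum}
Let $(P,\pi)$ satisfy \eqref{eq:degree}, and suppose $|\mu_2|>\sqrt d$. There are quantum algorithms with $O(\log n)$ qubits and $O(\sqrt n\log^8n)$ passes that, for any order of the edges,
\begin{enumerate}
\item distinguish $\PP$ from $\PP_0$ with error probability $o(1)$;
\item output $Y\in[-1,1]$ with $\EE[Y\Psi]\ge c$, for a constant $c>0$.
\end{enumerate}
\end{thm}

The two theorems together give the following.

\begin{cor}
A classical algorithm that achieves either guarantee of Theorem~\ref{thm:quantum} with the same number of passes needs $n^{\alpha-1/2-o(1)}=n^{\Omega(1)}$ bits of memory.
\end{cor}

\begin{remark}
For $\pi=(1/2,1/2)$ and $P=\left(\begin{smallmatrix}a&b\\b&a\end{smallmatrix}\right)$ with $(a-b)^2>2(a+b)$, the exponent is
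\[
\alpha=\frac{\log((a+b)/2)}{2\log(|a-b|/2)}.
\]
It tends to the optimal value $1$ at the threshold. We do not claim that it is optimal away from the threshold. Note also that the exponential separation concerns memory at a given number of passes. In terms of the product $ps$, the separation is polynomial.
\end{remark}

The proof of Theorem~\ref{thm:classical} has four steps. Section~\ref{sec:cells} divides the inputs into cells on which the algorithm is constant. Section~\ref{sec:likelihood} bounds the likelihood of a cell whose exposed graph has few paths. Section~\ref{sec:hessian} shows that a graph with few cycles has few paths. Section~\ref{sec:raising} combines these two statements. Theorem~\ref{thm:quantum} is proved in Section~\ref{sec:quantum}.

\section{Cells}\label{sec:cells}

In this section we describe what a classical algorithm can know about the graph. Set
\[
\theta\deq\frac{\mu_*}d,\qquad\kappa\deq\frac1\alpha-1,\qquad L\deq\lceil\log^3n\rceil,\qquad q\deq L^6,\qquad m\deq q^8,\qquad T\deq\frac{n^\alpha}{m^5}.
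\]
Then $0<\theta<1$, $0\le\kappa<1$, and $d\theta^2=d^\kappa$. We will prove \eqref{eq:tv} whenever
\begin{equation}\label{eq:budget}
ps\le n^\alpha/m^{11}.
\end{equation}

The pair $e_0\deq\{1,2\}$ is an edge with probability $O(1/n)$ under both $\PP$ and $\PP_0$, so we may omit it from the stream. Generate the order of the stream from a uniformly random order of all other pairs. Cut this list of pairs into consecutive blocks $E_1,\dots,E_m$ whose sizes differ by at most one. By hypergeometric concentration, with probability $1-o(1)$,
\begin{equation}\label{eq:blocks}
\text{every vertex lies in at most $2n/m$ pairs of each $E_i$.}
\end{equation}
Fix such an order, and fix the random string of the algorithm. Our estimates will be uniform in both, so \eqref{eq:tv} will follow by averaging. The input is now $(G_1,\dots,G_m)$, where $G_i\deq G\cap E_i$. Write $B_j(F,v)$ for the set of vertices within distance $j$ of $v$ in a graph $F$.

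\begin{dfn}\label{def:cell}
A \emph{cell} is a nonempty product set $R=R_1\times\dots\times R_m$ of inputs, together with sets $F_i\subseteq E_i$, that satisfies the following conditions. Here $F\deq\bigcup_iF_i$ and $F^+\deq F\cup\{e_0\}$.
\begin{enumerate}
\item[(C1)] Every $G_i\in R_i$ contains $F_i$ and has at least $(1-m^{-3})p_0|E_i|$ edges.
\item[(C2)] $\PP_0(J\subseteq G_i\mid R_i)\le((1+m^{-3})p_0)^{|J|}$ for every $J\subseteq E_i\setminus F_i$.
\item[(C3)] $F^+$ has at most $T$ edges, and $\theta^{2j}|B_j(F^+,v)|\le T^\kappa\log^2n$ for all $v$ and $j\ge0$.
\end{enumerate}
We call the edges of $F$ \emph{exposed}.
\end{dfn}

The next lemma is a version of the density-restoring partition of \cite{GPW,FMW1}.

\begin{lemma}\label{lem:cells}
There is a family of disjoint cells, of total $\PP_0$-probability $1-o(1)$, on each of which the output of the algorithm is constant.
\end{lemma}

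\begin{proof}
Record the memory after each block in each pass. There are at most $2^{mps}$ records, and the inputs with a given record form a product set. Restrict each factor to inputs with the number of edges required in (C1). Then discard the product sets of probability less than $2^{-mps}/n$. By the Chernoff bound, these steps lose probability $o(1)$.

We partition each factor of each remaining product set greedily. Let $R'$ be the part of the $i$th factor that is not yet assigned. Stop if $R'$ has less than a $1/n$ fraction of the probability of the factor. Otherwise, choose $F_i\subseteq E_i$ maximal under inclusion subject to
\[
\PP_0(F_i\subseteq G_i\mid R')\ge((1+m^{-3})p_0)^{|F_i|},
\]
and split off $R_i\deq\{G_i\in R':F_i\subseteq G_i\}$. The empty set satisfies this inequality, so $F_i$ exists. Maximality gives (C2). The left side is at most $p_0^{|F_i|}/\PP_0(R')\le p_0^{|F_i|}2^{mps}n^2$, so
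\[
|F_i|\le2m^3(mps+2\log n).
\]
Take all products of the resulting pieces. This loses probability at most $m/n$, and \eqref{eq:budget} gives $|F^+|\le T$.

It remains to bound the balls. Under $\PP_0$, the spheres around a vertex are dominated by the generations of a branching process with offspring law $\mathrm{Bin}(n,d/n)$. The $j$th generation divided by $d^j$ has an exponential moment that is bounded uniformly in $j$. A union bound over $v$ and $j\le\log_dn$ shows that, with probability $1-o(1)$, we have $|B_j(G,v)|\le Cd^j\log n$ for all $v$ and $j$. Adding $e_0$ at most triples this bound. Keep only the product sets that contain such an input. For these,
\[
|B_j(F^+,v)|\le\min\{2T,\,Cd^j\log n\}\le CT^\kappa d^{(1-\kappa)j}\log n.
\]
Since $d^{1-\kappa}=\theta^{-2}$, this proves (C3).
\end{proof}

For $J\subseteq E_i\setminus F_i$, define the coefficients
\[
c_i(J)\deq\EE_0\bigg[\prod_{e\in J}\frac{\one_{\{e\in G\}}-p_0}{1-p_0}\ \bigg|\ R_i\bigg].
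\]

\begin{lemma}\label{lem:coefficients}
In every cell, $|c_i(J)|\le(3p_0)^{|J|}$. Moreover, $\sum_{|J|=j}c_i(J)^2\le Cm^{-3}$ for $j=1,2$.
\end{lemma}

\begin{proof}
The first bound follows by expanding the product and using (C2). For the second, put $h(J)\deq\PP_0(J\subseteq G_i\mid R_i)$ and $N\deq|E_i\setminus F_i|$. We have $|F_i|\le T\le m^{-3}p_0|E_i|$. By (C1), every input in $R_i$ therefore has at least $(1-2m^{-3})p_0N$ edges outside $F_i$. Hence, for $j=1,2$,
\[
\sum_{|J|=j}h(J)\ge(1-Cm^{-3})\binom Njp_0^j.
\]
By (C2), each term is at most $(1+Cm^{-3})p_0^j$. It follows that $\sum_{|J|=j}|h(J)-p_0^j|\le Cm^{-3}(Np_0)^j$. Now
\begin{align*}
(1-p_0)\,c_i(\{e\})&=h(\{e\})-p_0,\\
(1-p_0)^2c_i(\{e,f\})&=\big(h(\{e,f\})-p_0^2\big)-p_0\big(h(\{e\})-p_0\big)-p_0\big(h(\{f\})-p_0\big).
\end{align*}
Thus $\sum_{|J|=j}|c_i(J)|\le Cm^{-3}(Np_0)^j$. Multiply by the first bound and use $Np_0^2\le d^2$.
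\end{proof}

\section{The likelihood of a cell}\label{sec:likelihood}

We now compare the probability of a cell under a block model with its probability under $\PP_0$. As in the corruption method of communication complexity \cite{BFS}, a bound in one direction will be enough.

We consider block models with any finite label set and prior $\pi$, in which $e=uv$ is present with probability $p_0(1+\phi_e)$, where
\begin{equation}\label{eq:kernel}
1+\phi_e=1-\vt+\vt K(\sigma(u),\sigma(v)),\qquad0\le K\le q,\qquad\sum_b\pi_bK(a,b)=1.
\end{equation}
Here $K$ is symmetric and $0<\vt\le\theta$. By the definition of $\mu_*$, the model $\SBM_n(P,\pi)$ has this form with $\vt=\theta$. Given $\sigma$, the likelihood ratio of the pair $e$ is $1+\phi_e(\one_{\{e\in G\}}-p_0)/(1-p_0)$. Therefore, for every cell,
\begin{equation}\label{eq:ratio}
\frac{\PP(R\mid\sigma)}{\PP_0(R)}=\prod_{e\in F}(1+\phi_e)\prod_{i=1}^mg_i(\sigma),\qquad g_i(\sigma)\deq\sum_{J\subseteq E_i\setminus F_i}c_i(J)\prod_{e\in J}\phi_e\ \ge0.
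\end{equation}

\subsection{Unexposed edges}

We first show that the factors $g_i$ are close to $1$ when the labels are nearly independent.

\begin{dfn}
A partition of $[n]$ into clusters $S$ is \emph{fine} if $\sum_S|S|(|S|-1)\le n/m^3$. A graph on $[n]$ is fine if its connected components form a fine partition.
\end{dfn}

\begin{prop}\label{prop:soft}
Let $\nu$ be a law on labelings under which each $\sigma(u)$ has law $\pi$, and the restrictions of $\sigma$ to the clusters of some fine partition are independent. Then, for every cell and every model \eqref{eq:kernel},
\[
\EE_\nu\Big(1-\prod_{i=1}^mg_i\Big)_+\le\frac Cq,
\]
where $C$ depends only on $d$.
\end{prop}

\begin{proof}
Since $g_i\ge0$, we have $1-\prod_ig_i\le\sum_i|g_i-1|$. As $m=q^8$, it is enough to show that
\begin{equation}\label{eq:variance}
\EE_\nu(g_i-1)^2\le Cq^6m^{-3}.
\end{equation}
Write $g_i-1=g^{(1)}+g^{(2)}+g^{(\ge3)}$ according to the size of $J$.

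Call a pair $(J,J')$ of subsets of $E_i$ \emph{closed} if no cluster contains exactly one of the $2|J|+2|J'|$ endpoints, counted with multiplicity. If the pair is not closed, then $\EE_\nu\prod_{e\in J}\phi_e\prod_{e\in J'}\phi_e=0$, as one sees by averaging over the label of the lone endpoint. In every case this expectation has absolute value at most $q^{|J|+|J'|}$. To count closed pairs, we use
\begin{equation}\label{eq:sizes}
\sum_S|S|^2\le2n,\qquad\sum_{|S|\ge2}|S|^2\le\frac{2n}{m^3}.
\end{equation}

\textbf{High degrees.} Let $N_k$ be the number of closed pairs with $|J|+|J'|=k$. Give each cluster an independent variable $\xi_S$ that equals $2$ with probability $1/3$ and $-1$ otherwise. Put $\xi_u\deq\xi_S$ for $u\in S$. These variables have mean zero, and all their higher moments are at least $1$. Hence, for $0<x\le1/2$,
\[
\sum_kN_kx^k\le\EE\prod_{uv\in E_i}(1+x\xi_u\xi_v)^2\le\EE\exp\Big(x\sum_{S,S'}M_{SS'}\xi_S\xi_{S'}\Big),
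\]
where $M_{SS'}$ counts the pairs $(u,v)\in S\times S'$ with $uv\in E_i$. We have $\tr M\le n/m^3$, and \eqref{eq:sizes} gives
\[
\|M\|_{\mathrm F}^2\le2|E_i|+8n^2/m^3\le Cn^2/m.
\]
By the Hanson--Wright inequality \cite{RV}, the quadratic form exceeds its mean $2\tr M$ by $z\|M\|_{\mathrm F}$ with probability at most $C\re^{-cz}$. The last expectation is therefore bounded when $x=c\sqrt m/n$ and $c$ is small. Thus $N_k\le C(Cn/\sqrt m)^k$. By Lemma~\ref{lem:coefficients},
\[
\EE_\nu\big(g^{(\ge3)}\big)^2\le\sum_{k\ge6}N_k(3p_0q)^k\le Cq^6m^{-3}.
\]

\textbf{Low degrees.} Let $|J|=|J'|=j\in\{1,2\}$, and group the $4j$ endpoints of a closed pair by cluster. By \eqref{eq:sizes}, a group of size $a\ge2$ can be placed in at most $(2n)^{a/2}$ ways. If its cluster is not a single vertex, there are at most $(2n/m^3)^{a/2}$ ways. So at most $Cn^{2j}/m^3$ closed pairs meet such a cluster.

In every other closed pair, the multigraph formed by $J$ and $J'$ has minimum degree at least two. If $J\ne J'$, then $j=2$, and this multigraph either is a $4$-cycle or has at most three vertices. By \eqref{eq:blocks}, there are at most $Cn^4/m^3$ such pairs. Lemma~\ref{lem:coefficients} now gives
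\[
\EE_\nu\big(g^{(j)}\big)^2\le q^{2j}\Big(\sum_{|J|=j}c_i(J)^2+Cn^{2j}m^{-3}(3p_0)^{2j}\Big)\le Cq^4m^{-3}.
\]
This proves \eqref{eq:variance}.
\end{proof}

\subsection{Exposed edges}

The effect of the exposed edges is measured by weighted counts of cycles and paths. A path has no repeated vertex.

\begin{dfn}
Let $F$ be a graph on $[n]$ and let $0<\vt<1$. For $U\subseteq F$, let $\partial U$ be the set of vertices of odd degree in $U$. Define
\[
Z_F(\vt)\deq\sum_{\partial U=\emptyset}\vt^{|U|},\qquad W_{uv}\deq\sum_{\text{paths }\gamma\text{ from }u\text{ to }v}\vt^{|\gamma|},\qquad\chi_F(\vt)\deq\sum_{u\ne v}W_{uv}.
\]
\end{dfn}

The sum of $\vt^{|\mathcal C|}$ over the cycles $\mathcal C$ of $F$ is at most $Z_F(\vt)-1$.

Let $\omega$ be \emph{$\vt$-percolation} on $F$, which keeps each edge independently with probability $\vt$. Let $\cyc(\omega)$ be the dimension of its cycle space. Then $\omega$ has $2^{\cyc(\omega)}$ subsets $U$ with $\partial U=\emptyset$. For $u\ne v$, it has the same number with $\partial U=\{u,v\}$ if $u$ and $v$ are connected in $\omega$, and none otherwise. Each such $U$ is the disjoint union of a path from $u$ to $v$ and an even subgraph. Consequently,
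\begin{equation}\label{eq:ising}
Z_F=\EE\,2^{\cyc(\omega)},\qquad W_{uv}\le\EE\big[2^{\cyc(\omega)}\one_{\{u\leftrightarrow v\}}\big]\le Z_F\min\{1,W_{uv}\}.
\end{equation}

We now define the auxiliary model $\PP_\vt$. Its label set is $[q]$, with $\pi$ uniform and $K(a,b)=q\one_{\{a=b\}}$. Its labels are drawn from the probability measure $(1+\phi_{e_0})\pi^{\otimes n}$. Given the labels, the pairs other than $e_0$ are sampled according to \eqref{eq:kernel}.

\begin{prop}\label{prop:potts}
If a cell satisfies $\chi_{F^+}(\vt)\le n/m^4$, then
\[
\frac{\PP_\vt(R)}{\PP_0(R)}\ge1-\frac Cq+\frac q2\big(Z_{F^+}(\vt)-1\big).
\]
\end{prop}

\begin{proof}
Let $\omega$ be $\vt$-percolation on $F^+$. We use the random-cluster expansion \cite{FK}
\[
\prod_{e\in F^+}(1+\phi_e)=\EE_\omega\prod_{uv\in\omega}K(\sigma(u),\sigma(v)).
\]
Multiplying $\pi^{\otimes n}$ by the product on the right gives $q^{\cyc(\omega)}\nu_\omega$, where $\nu_\omega$ assigns independent uniform labels to the components of $\omega$. By \eqref{eq:ratio} and Proposition~\ref{prop:soft},
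\[
\frac{\PP_\vt(R)}{\PP_0(R)}=\EE_\omega\Big[q^{\cyc(\omega)}\,\EE_{\nu_\omega}\prod_ig_i\Big]\ge\Big(1-\frac Cq\Big)\EE\big[q^{\cyc(\omega)}\one_{\{\omega\text{ fine}\}}\big].
\]
Write $Z=Z_{F^+}(\vt)$. Markov's inequality and \eqref{eq:ising} give
\begin{equation}\label{eq:fine}
\PP(\omega\text{ not fine})\le\frac1m,\qquad\EE\big[2^{\cyc(\omega)}\one_{\{\omega\text{ not fine}\}}\big]\le\frac Zm.
\end{equation}
For every integer $k\ge0$ we have $q^k\ge1+(q-1)(2^k-1)$. Therefore
\begin{align*}
\EE\big[q^{\cyc(\omega)}\one_{\{\omega\text{ fine}\}}\big]&\ge1-\frac1m+(q-1)\Big(\Big(1-\frac1m\Big)Z-1\Big)\\
&=1-\frac qm+(q-1)\Big(1-\frac1m\Big)(Z-1).
\end{align*}
Since $Z\ge1$, the claim follows.
\end{proof}

\section{The Bethe Hessian of a graph with few cycles}\label{sec:hessian}

In this section, $F$ is any simple graph on $[n]$, and constants depend only on $\theta$. Let $B$ be the non-backtracking matrix of $F$, with spectral radius $\rho$. Let $A^{(j)}_{uv}$ count the non-backtracking walks of length $j$ from $u$ to $v$. The trace $\tr B^j$ counts the closed walks of length $j$ that are non-backtracking when read cyclically. We call these \emph{circuits}. When $\vt\rho<1$, the usual recursion for $A^{(j)}$ gives
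\begin{equation}\label{eq:green}
\Sigma(\vt)\deq\sum_{j\ge0}\vt^jA^{(j)}=(t^2-1)H(t,F)^{-1},\qquad t=1/\vt.
\end{equation}
This matrix is positive definite, since it tends to $I$ as $\vt\to0$ and stays invertible while $\vt\rho<1$.

\begin{prop}\label{prop:gap}
Let $0<\vt\le\theta$, and put $\vt_0\deq\vt\re^{-1/L}$. Suppose that $Z_F(\vt_0)\le1+L^{-4}$. Then $\vt\rho<1$, and
\[
\|\Sigma(\vt)\|\le CV\log^6n,\qquad\text{where}\qquad V\deq\max_{v,\,j\ge0}\theta^{2j}|B_j(F,v)|.
\]
\end{prop}

We first bound the short walks, then the spectral radius, and finally the norm.

\subsection{Short walks}

\begin{lemma}\label{lem:short}
Let $0<y<1$ and $\ell\ge1$. Suppose that $Z_F(y)\le2$ and that $\beta\deq\sum_{|\mathcal C|\le\ell}2|\mathcal C|y^{|\mathcal C|}\le1/4$, where the sum is over cycles. Then
\[
\max_{u,v}\sum_{j=0}^\ell y^jA^{(j)}_{uv}\le4,\qquad\sum_{j=1}^\ell y^j\tr B^j\le4\ell\beta.
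\]
\end{lemma}

\begin{proof}
Let $h$ be the maximum on the left. By \eqref{eq:ising}, the paths between two given vertices have total weight at most $2$. Cut any other non-backtracking walk at the first time it revisits a vertex. This writes it as a path, followed by a rooted oriented cycle, followed by a non-backtracking walk. Hence $h\le2+2\beta h$, so $h\le4$. Every circuit has a rotation that begins with a cycle, and the rest of that rotation is a non-backtracking walk with prescribed endpoints. The second sum is thus at most $\ell\beta h$.
\end{proof}

Under the hypothesis of Proposition~\ref{prop:gap}, we may take $y=\vt_0$ and $\ell=L$, with $\beta\le2L^{-3}$. This gives
\begin{equation}\label{eq:short}
\max_{u,v}\sum_{j=0}^L\vt_0^jA^{(j)}_{uv}\le4,\qquad\sum_{j=1}^L\vt_0^j\tr B^j\le8L^{-2}.
\end{equation}

\subsection{The spectral radius}

We next show that a large spectral radius would force many short circuits. Let $\theta_1\deq(1+\theta)/2$, and let $k$ be the least integer with $\theta_1^k\le n^{-4}$. Thus $k$ has order $\log n$.

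\begin{lemma}\label{lem:radius}
Under the hypothesis of Proposition~\ref{prop:gap}, $\vt_0\rho\le\re^{-1/k}$.
\end{lemma}

\begin{proof}
Suppose not, and put $y\deq1/\rho$. Then $y<\vt_0\re^{1/k}\le\theta_1$, and $y^j\le\re^6\vt_0^j$ for $j\le6k$. We will construct a matrix whose operator norm exceeds its Frobenius norm.

Let $x\ge0$ be a right Perron eigenvector of $B$, and write $\bar e$ for the reversal of a directed edge $e$. At each non-isolated vertex, choose one outgoing edge with the largest value of $x$ and call it \emph{heavy}. The other outgoing edges are \emph{light}. Let $w(v)$ be the sum of $x$ over all edges leaving $v$, and let $w'(v)$ be the sum over the light ones. For $e=(u,v)$, the eigenvector equation gives
\begin{equation}\label{eq:perron}
x(e)=y\big(w(v)-x(\bar e)\big)\ge yw'(v).
\end{equation}
Applying this equation to both $e$ and $\bar e$ gives
\begin{equation}\label{eq:harnack}
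w(v)=y^{-1}x(e)+x(\bar e)\ge yx(e)+x(\bar e)=yw(u).
\end{equation}
If $e=(u,v)$ attains the largest value $x_{\max}$ of $x$, then $w(v)\ge x_{\max}/y$ and $w'(v)\ge x_{\max}(1-y)/y$. By \eqref{eq:perron},
\begin{equation}\label{eq:normalize}
\sum_ex(e)x(\bar e)\ge y\sum_vw(v)w'(v)\ge\frac{1-y}y\,x_{\max}^2>0.
\end{equation}
Normalize $x$ so that the left side equals $1$. Put $a_v\deq(w'(v)/w(v))^{1/2}\le1$, with $a_v=0$ if $w(v)=0$, and define
\[
M^{(\ell)}_{uv}\deq y^\ell a_uA^{(\ell)}_{uv}a_v.
\]

\textbf{The operator norm.} Let $e_1,\dots,e_{3k}$ be the stationary non-backtracking walk in which any $j+1$ consecutive edges equal $(f_0,\dots,f_j)$ with probability $x(\bar f_0)y^jx(f_j)$. These probabilities are consistent by the eigenvector equation.

A walk of $k$ heavy edges is determined by its first vertex. By \eqref{eq:normalize}, the edges $e_{2k+1},\dots,e_{3k}$ are therefore all heavy with probability at most $ny^k/(1-y)\le1/4$. The same bound applies to $\bar e_k,\dots,\bar e_1$. So there are indices $i\le k$ and $i'>2k$ such that $\bar e_i$ and $e_{i'}$ are both light with probability at least $1/(2k^2)$. Set $\ell\deq i'-i-1\in[k,3k]$ and $f\deq\sqrt{ww'}$. Then
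\begin{equation}\label{eq:lower}
\frac1{2k^2}\le y^{\ell+1}\sum_{u,v}w'(u)A^{(\ell)}_{uv}w'(v)=y\langle f,M^{(\ell)}f\rangle\le\|M^{(\ell)}\|,
\end{equation}
since $y\|f\|^2\le1$ by \eqref{eq:normalize}.

\textbf{The Frobenius norm.} We claim that, for every vertex $z$ and every $j\ge0$,
\begin{equation}\label{eq:tail}
\sum_vy^{2j}A^{(j)}_{zv}a_v^2\le1.
\end{equation}
This is clear for $j=0$. It is also clear if $w(z)=0$, because \eqref{eq:harnack} then forces $w=0$ on the component of $z$. Otherwise, consider a walk of length $j$ from $z$ to $v$ with last edge $e$. By \eqref{eq:harnack}, $y^j\le w(v)/w(z)$. With \eqref{eq:perron}, this gives
\[
y^{2j}a_v^2\le\frac{y^jw'(v)}{w(z)}\le\frac{y^{j-1}x(e)}{w(z)}.
\]
By the eigenvector equation, the right side sums to $1$ over the non-backtracking walks. This proves \eqref{eq:tail}.

Now $\|M^{(\ell)}\|_{\mathrm F}^2$ is the sum of $y^{2\ell}a_u^2a_v^2$ over ordered pairs of non-backtracking walks of length $\ell$ with the same endpoints $u,v$. By \eqref{eq:short}, pairs of equal walks contribute at most $Cn^2y^\ell\le Cn^{-2}$.

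For two distinct walks, remove their longest common initial and final segments. The two middle parts have different first edges and different last edges. One followed by the reverse of the other is thus a circuit of length at most $2\ell$, and this circuit determines both middle parts. Fix the circuit and the length of the initial segment, and sum over the two common segments using \eqref{eq:tail}. By \eqref{eq:short},
\[
\|M^{(\ell)}\|_{\mathrm F}^2\le Cn^{-2}+\ell\sum_{j=1}^{2\ell}y^j\tr B^j\le CkL^{-2}\le C\log^{-5}n.
\]
But \eqref{eq:lower} gives $\|M^{(\ell)}\|^2\ge c\log^{-4}n$, a contradiction.
\end{proof}

\subsection{The spectral gap}

It remains to compare the Bethe Hessian of $F$ with that of its universal cover.

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
By Lemma~\ref{lem:radius}, $\vt\rho\le\re^{-1/(2k)}$, so $\Sigma=\Sigma(\vt)$ is well defined. Using \eqref{eq:short} for $j\le L$ and $\tr B^j\le n^2\rho^j$ for $j>L$, we obtain
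\begin{equation}\label{eq:circuits}
\sum_{j\ge1}\vt^j\tr B^j=o(1).
\end{equation}
Every even subgraph is an edge-disjoint union of cycles, so $Z_F(\vt)\le\prod_{\mathcal C}(1+\vt^{|\mathcal C|})\le2$. Lemma~\ref{lem:short} now applies with $y=\vt$ and every $\ell$. Hence all entries of $\Sigma$ are at most $4$.

Let $b_j\deq\max_z\sum_vA^{(j)}_{zv}$ and $\Lambda\deq(\sum_{j\ge0}\vt^j\sqrt{b_j})^2$. Cauchy--Schwarz for the positive definite matrix $\Sigma$ gives
\[
\vt^j\sum_vA^{(j)}_{zv}\le\big\langle\one_{\{z\}},\Sigma\one_{B_j(F,z)}\big\rangle\le2\big(\|\Sigma\|\,|B_j(F,z)|\big)^{1/2}.
\]
Thus $\vt^{2j}b_j\le2(\|\Sigma\|\min\{V,n\theta^{2j}\})^{1/2}$. Since $V\ge1$, summing over $j$ yields
\begin{equation}\label{eq:Lambda}
\Lambda\le C\big(\|\Sigma\|V\big)^{1/2}\log^2n.
\end{equation}

Let $\mathcal H\deq\Sigma^{-1}=H(t,F)/(t^2-1)$, and let $\widetilde{\mathcal H}$ be its lift to the universal cover of each component of $F$. Consider the kernel $\widetilde\Sigma_{uv}\deq\vt^{\dist(u,v)}$ on such a tree. It is positive semidefinite, as it is the covariance of a two-state broadcast process. We bound its norm as in Haagerup's inequality \cite{Haa}. Root the tree, and let $U_j(z,u)$ be the indicator that $z$ is the $j$th ancestor of $u$. Then $\|U_j\|\le\sqrt{b_j}$. With $U\deq\sum_j\vt^jU_j$, we have $0\le\widetilde\Sigma\le U^{\mathsf T}U$ entrywise, so $\|\widetilde\Sigma\|\le\Lambda$. The identity \eqref{eq:green} on the tree reads $\widetilde{\mathcal H}\widetilde\Sigma=I$. Therefore $\widetilde{\mathcal H}\succeq\Lambda^{-1}I$.

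Choose a lift $\tilde v$ of each vertex $v$, and put
\[
\Phi(\tau)\deq\sum_{v\in[n]}\Big(\big(\re^{-\tau\mathcal H}\big)_{vv}-\big(\re^{-\tau\widetilde{\mathcal H}}\big)_{\tilde v\tilde v}\Big)\ \ge\ \re^{-\tau/\|\Sigma\|}-n\re^{-\tau/\Lambda}.
\]
The off-diagonal entries of $\widetilde{\mathcal H}$ are nonpositive, so $\re^{-\tau\widetilde{\mathcal H}}$ has nonnegative entries. Moreover, $(\re^{-\tau\mathcal H})_{vv}$ is the sum of its entries from $\tilde v$ to all lifts of $v$. Hence $\Phi\ge0$.

A non-backtracking walk of positive length from $v$ to itself consists of a non-backtracking tail, a circuit, and the same tail reversed. By \eqref{eq:circuits},
\[
\int_0^\infty\Phi(\tau)\,d\tau=\sum_v(\Sigma_{vv}-1)\le\Big(\sum_{j\ge1}\vt^j\tr B^j\Big)\Big(\sum_{j\ge0}\vt^{2j}b_j\Big)\le\Lambda.
\]
On the other hand, integrating the lower bound for $\Phi$ over $\tau\ge\tau_0\deq\Lambda\log n$ gives
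\[
\Lambda\ge\|\Sigma\|\re^{-\tau_0/\|\Sigma\|}-\Lambda\ge\|\Sigma\|-\tau_0-\Lambda.
\]
So $\|\Sigma\|\le(2+\log n)\Lambda$. Together with \eqref{eq:Lambda}, this proves the proposition.
\end{proof}

\section{Raising the signal}\label{sec:raising}

We now alternate Propositions~\ref{prop:potts} and~\ref{prop:gap}. The factor $q$ in the first of these keeps the errors from building up.

\begin{prop}\label{prop:good}
Among the cells of Lemma~\ref{lem:cells}, those with
\[
Z_{F^+}(\theta)\le1+L^{-4}\qquad\text{and}\qquad\chi_{F^+}(\theta)\le n/m^4
\]
have total $\PP_0$-probability $1-o(1)$.
\end{prop}

\begin{proof}
For $1\le j\le L^2$, put $\vt_j\deq\theta\re^{-(L^2-j)/L}$. Let $\mathcal G_0$ be the family of all these cells. Let $\mathcal G_j$ consist of the cells of $\mathcal G_{j-1}$ with $Z_{F^+}(\vt_j)\le1+L^{-4}$, and set $\epsilon_j\deq1-\sum_{R\in\mathcal G_j}\PP_0(R)$.

We claim that every cell of $\mathcal G_{j-1}$ satisfies $\chi_{F^+}(\vt_j)\le n/m^4$. For $j=1$, this holds because $\vt_1\le n^{-2}$. For $j\ge2$, we apply Proposition~\ref{prop:gap} with (C3). As $F^+$ has at most $2T$ non-isolated vertices,
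\[
\chi_{F^+}(\vt_j)\le2T\|\Sigma(\vt_j)\|\le CT^{1+\kappa}\log^8n\le\frac{Cn\log^8n}{m^5}\le\frac n{m^4}.
\]

We may therefore sum Proposition~\ref{prop:potts} over $\mathcal G_{j-1}$. The cells are disjoint, and $Z_{F^+}\ge1$ always, so
\[
1\ge\sum_{R\in\mathcal G_{j-1}}\PP_{\vt_j}(R)\ge1-\epsilon_{j-1}-\frac Cq+\frac q{2L^4}(\epsilon_j-\epsilon_{j-1}).
\]
Since $q=L^6$, this says that
\[
\epsilon_j+\frac Cq\le\Big(1+\frac2{L^2}\Big)\Big(\epsilon_{j-1}+\frac Cq\Big).
\]
Hence $\epsilon_{L^2}\le\re^2(\epsilon_0+C/q)=o(1)$. Every cell of $\mathcal G_{L^2}$ has both required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
Fix a cell as in Proposition~\ref{prop:good}. The probability that $\theta$-percolation on $F^+$ contains a cycle is at most $L^{-4}$. By \eqref{eq:fine}, it is therefore a fine forest with probability $1-o(1)$. This remains true conditioned on $e_0$ being kept, an event of probability $\theta$. So, with probability $1-o(1)$, $\theta$-percolation $\omega$ on $F$ is a fine forest in which $1$ and $2$ lie in different components.

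Write $\SBM_n(P,\pi)$ in the form \eqref{eq:kernel} with $\vt=\theta$. For such a forest $\omega$, the measure
\[
\nu_\omega\deq\prod_{uv\in\omega}K(\sigma(u),\sigma(v))\,\pi^{\otimes n}
\]
is the law of independent stationary Markov chains on the trees of $\omega$. Proposition~\ref{prop:soft} applies to it, and $\sigma(1),\sigma(2)$ are independent under it. Expand \eqref{eq:ratio} over $\omega$ as in the proof of Proposition~\ref{prop:potts}, and drop the other terms, which are nonnegative. For all $a,b\in[r]$, this gives
\[
\PP\big(R,\ \sigma(1)=a,\ \sigma(2)=b\big)\ge(1-o(1))\,\PP_0(R)\,\pi_a\pi_b,
\]
uniformly over these cells. The right sides sum to $1-o(1)$, and the output is constant on each cell. This proves \eqref{eq:tv}.

Now suppose that the algorithm writes a labeling $\widehat\sigma$. Choose $C_0$ so that the hypothesis implies $ps\le n^\alpha/m^{12}$. For any $u\ne v$, we can remember $\widehat\sigma(u)$ and $\widehat\sigma(v)$ with $O(1)$ additional bits and still satisfy \eqref{eq:budget}. By symmetry, \eqref{eq:tv} holds for $u,v$ in place of $1,2$, uniformly in the pair. Expanding the square therefore gives, for all $a,b\in[r]$,
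\[
\EE\Big(\frac1n\sum_u\big(\one_{\{\sigma(u)=a\}}-\pi_a\big)\one_{\{\widehat\sigma(u)=b\}}\Big)^2=o(1).
\]
Hence $\ov(\sigma,\widehat\sigma)\to0$ in probability.
\end{proof}

\section{Quantum recovery}\label{sec:quantum}

In this section, assume that $|\mu_2|>\sqrt d$. Put $t\deq\operatorname{sign}(\mu_2)\sqrt d$ and $H\deq H(t,G)$.

\subsection{The outlier}

We use the following result, in which the community sizes are fixed at $\pi_an$ (rounded to integers).

\begin{thm}[{\cite[Theorem 2.2]{DM2} and \cite[Corollary 3.4]{DM1}}]\label{thm:DM}
There is a strictly increasing function $\delta:(\sqrt d,d]\to(0,\infty)$, depending only on $d$, such that the following holds for every small fixed $\epsilon>0$, with probability $1-o(1)$. The eigenvalues of $H(\pm\sqrt d,G)$ below $-\epsilon$ are $-\delta(|\mu_i|)+o(1)$, one for each $i$ with $\pm\mu_i>\sqrt d$. For each such $i$, the projection of $X_i$ onto the span of the eigenvectors associated with the value $\mu_i$ has norm at least $c\sqrt n$.
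\end{thm}

Set $\lambda\deq-\delta(|\mu_2|)$. We transfer what we need to independent labels.

\begin{lemma}\label{lem:window}
There are $c,\gamma>0$ such that the following hold with probability $1-o(1)$. Under $\PP_0$, the matrix $H$ has no eigenvalue in $[\lambda-2\gamma,\lambda+2\gamma]$. Under $\PP$, it has at most $r$ eigenvalues there, and
\[
\big\|\one_{[\lambda-\gamma,\lambda+\gamma]}(H)X_2\big\|^2\ge cn.
\]
\end{lemma}

\begin{proof}
Since $|\mu_2|<d$, we may choose $\gamma$ so that $\lambda$ is at distance more than $3\gamma$ from both $0$ and $-\delta(d)$. The assertion for $\PP_0$ is then Theorem~\ref{thm:DM} with all entries of $P$ equal to $d$.

Under $\PP$, the non-backtracking matrix has at most $r$ eigenvalues of modulus greater than $\sqrt d+o(1)$. This is \cite[Theorem 4]{BLM}, which allows polynomially small errors in the community proportions. For $|t'|>1$, the number of negative eigenvalues of $H(t',G)$ is at most the number of real non-backtracking eigenvalues of modulus greater than $|t'|$ \cite[Lemma 5.4]{MRW}. If $t'$ has the sign of $t$ and $|t'|>|t|$, then $D\succeq0$ gives
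\[
\frac{H(t,G)}{|t|}\succeq\frac{H(t',G)}{|t'|}-2|t'-t|\,I.
\]
Taking $t'$ fixed and close to $t$ shows that $H$ has at most $r$ eigenvalues below $-\gamma$.

For the last assertion, let $\sigma'$ be a uniformly random labeling with fixed community sizes, and sample $G'$ from it. Draw multinomial community sizes independently. Reach these sizes by relabeling uniformly chosen vertices of the communities that are too large, and resample all pairs that meet a relabeled vertex. The resulting pair $(G,\sigma)$ has law $\PP$.

Both graphs have maximum degree at most $\log n$ with probability $1-o(1)$. Let $S$ consist of the relabeled vertices and their neighbors in either graph. Given $(G',\sigma')$ with this degree bound, each vertex belongs to $S$ with probability $O(n^{-1/2}\log n)$.

Let $X_2'\deq\varphi_2\circ\sigma'$, and let $v$ be its normalized projection from Theorem~\ref{thm:DM}. By Markov's inequality, $\|v\one_S\|\le n^{-1/5}$ with probability $1-o(1)$. The matrix $H(t,G)-H(t,G')$ is supported on $S\times S$ and has norm $O(\log n)$. Hence $\|(H-\lambda I)v\|=o(1)$. Also $\|X_2-X_2'\|=o(\sqrt n)$, so $\langle v,X_2\rangle\ge c\sqrt n$. The spectral theorem completes the proof.
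\end{proof}

\subsection{Filtering in a stream}

Let $\Delta\deq\lceil\log n\rceil$. In the next lemma, $G$ is any graph of maximum degree at most $\Delta$.

\begin{lemma}\label{lem:filter}
There is a polynomial $f$, independent of $G$, such that every eigenvalue $z$ of $H$ satisfies
\[
0\le f(z)\le1,\qquad f(z)\ge1-\tfrac1n\ \text{ if }|z-\lambda|\le\gamma,\qquad f(z)\le\tfrac1n\ \text{ if }|z-\lambda|\ge2\gamma.
\]
Given an $n\times n$ density matrix $\varrho$ independent of $G$, put $y\deq n\tr(\varrho f(H)^2)$. There is a quantum algorithm with $O(\log n)$ qubits and $O(\sqrt n\log^8n)$ passes that estimates $y$ to within $o(1)(1+y)$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
\textbf{Two involutions.} Number the neighbors of each vertex in the order of the stream. Define an involution $\mathsf R$ of $[n]\times[\Delta]$ as follows. It sends $(v,i)$ to $(w,j)$ if $w$ is the $i$th neighbor of $v$ and $v$ is the $j$th neighbor of $w$. It fixes $(v,i)$ if $i>\deg(v)$. Let $\mathsf S$ be the diagonal operator with entry $1$ when $i\le\deg(v)$ and $-1$ otherwise.

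Both can be applied in superposition with $O(1)$ passes and $O(\log n)$ qubits. Indeed, on reading an edge that contains $v$, increase a counter modulo $n$. If the counter then equals $i$, add the other endpoint bitwise to a second register. Each such step permutes the basis states, and a second pass resets the counter. The degree of $v$ and the index $j$ are found in the same way. After uncomputing the workspace, we obtain $\mathsf S$ and the map $|z,z'\rangle\mapsto|z,z'\oplus\mathsf R(z)\rangle$. Applying this map, swapping the registers, and applying it again sends $|z,0\rangle$ to $|\mathsf R(z),0\rangle$. Controlled versions are obtained by controlling each step.

\textbf{The walk.} Let $\mathsf W_0$ be the isometry $|v\rangle\mapsto\Delta^{-1/2}\sum_i|v,i\rangle$. Then
\[
\mathsf W_0^*\mathsf R\mathsf W_0=I+\frac{A-D}\Delta,\qquad\mathsf W_0^*\mathsf S\mathsf W_0=\frac{2D}\Delta-I.
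\]
The matrix $H$ is a linear combination of these two matrices and $I$. We can therefore write
\[
H=aI+bM,\qquad M=\mathsf W^*\mathsf V\mathsf W,\qquad\mathsf V=(\pm\mathsf R)\oplus(\pm\mathsf S),
\]
where $0<b=O(\Delta)$, and $a$, $b$, the signs and the isometry $\mathsf W$ do not depend on $G$. Put $\mathsf U\deq(2\mathsf W\mathsf W^*-I)\mathsf V$. Since $\mathsf V^2=I$, we have $(\mathsf U+\mathsf U^{-1})\mathsf W=2\mathsf WM$. Also $\mathsf W^*\mathsf U\mathsf W=M$. It follows that $\mathsf W^*\mathsf U^j\mathsf W=T_j(M)$, where $T_j$ is the $j$th Chebyshev polynomial.

\textbf{The filter.} Let $g$ be the Bernstein polynomial on $[-1,1]$, of degree $\lceil C\Delta^2\log n\rceil$, of the indicator of $\{x:|a+bx-\lambda|\le3\gamma/2\}$. By Hoeffding's inequality, $f(z)\deq g((z-a)/b)$ has the stated properties. Write $g=\sum_jg_jT_j$. As $|g|\le1$ on $[-1,1]$, we have $|g_j|\le2$, so $\Gamma\deq\sum_j|g_j|=O(\log^3n)$.

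Following \cite{CKS}, prepare a register in the state $\sum_j(|g_j|/\Gamma)^{1/2}|j\rangle$. Apply $\mathsf W$ to a purification of $\varrho$, and then apply $\operatorname{sign}(g_j)\mathsf U^j$ controlled on $j$. Call the result a success if the first register is in its initial state and the second lies in the range of $\mathsf W$. The success probability is $\zeta=y/(n\Gamma^2)$. This procedure and its inverse each use $O(\log^3n)$ passes.

Amplitude estimation \cite[Theorem 12]{BHMT} uses $O(N)$ calls to them and $O(\log N)$ further qubits. For each integer $h\ge2$, it estimates $\zeta$ with error $O(h\sqrt\zeta/N+h^2/N^2)$, with probability at least $1-1/(2h-2)$. Take $h=\lceil\log n\rceil$ and $N$ of order $\Gamma\sqrt n\log^2n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Under both models, the maximum degree is at most $\Delta$ with probability $1-o(1)$. For detection, apply Lemma~\ref{lem:filter} with $\varrho=I/n$, so that $y=\tr f(H)^2$. By Lemma~\ref{lem:window}, with probability $1-o(1)$, we have $y\le1/n$ under $\PP_0$ and $y\ge1-o(1)$ under $\PP$. Comparing the estimate with $1/2$ proves (1).

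For (2), let $\mathcal E$ be the event that the degree bound holds, $\tr f(H)^2\le r+1$, and $\|f(H)X_2\|^2\ge cn$. For small $c$, it has probability $1-o(1)$ by Lemma~\ref{lem:window}. It is invariant under permutations of the vertices. Put $Y_0\deq n(f(H)^2)_{12}$. Averaging over ordered pairs of distinct vertices gives
\begin{align*}
\EE[\one_{\mathcal E}Y_0\Psi]&=\frac1{n-1}\,\EE\Big[\one_{\mathcal E}\Big(\sum_{i\ge2}\|f(H)X_i\|^2-O\big(\tr f(H)^2\big)\Big)\Big]\ge c-o(1),\\
\EE[\one_{\mathcal E}Y_0^2]&\le\frac n{n-1}\,\EE\big[\one_{\mathcal E}\tr f(H)^4\big]\le2(r+1).
\end{align*}

Apply Lemma~\ref{lem:filter} to the two states $(|1\rangle\pm|2\rangle)/\sqrt2$, and call the corresponding values $y_\pm$. Then $Y_0=(y_+-y_-)/2$. The same averaging gives $\EE[\one_{\mathcal E}(y_++y_-)]\le2(r+1)$. So we obtain an estimate of $Y_0$ whose error tends to zero in probability.

Truncate this estimate to $[-\ell,\ell]$, divide by $\ell$, and output the result. By the second moment bound, truncation changes the correlation with $\Psi$ by $O(1/\ell)$. For a sufficiently large constant $\ell$, the output therefore satisfies $\EE[Y\Psi]\ge c/(2\ell)$.
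\end{proof}

\end{document}
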